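\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\sE}{\mathsf E}
\newcommand{\sX}{\mathsf X}
\newcommand{\sW}{\mathsf W}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\hT}{\widehat T}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Ext}{Ext}
\DeclareM_athOperatorPlaceholder

\begin{document}

\title{Spin chains and Feigin--Fuchs modules in arbitrary rank}
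\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a root of unity, the twisted XXZ chains are modules over the affine Temperley--Lieb algebra. Their Loewy diagrams, found by Pinet and Saint-Aubin, resemble those of the Feigin--Fuchs modules over the Virasoro algebra. We extend both descriptions to arbitrary rank. Every Wakimoto module over an untwisted affine Lie algebra, at a positive rational shifted level, is shown to be rigid and of finite Loewy length. Its layers are obtained by letting the Kazhdan--Lusztig basis act on Lusztig's periodic module. The same holds for the Fock modules of the principal W-algebras in all non-degenerate blocks, which include those of the minimal models. The twisted $U_q\mathfrak{sl}_n$ chains, seen as modules over the affine Hecke algebra, are truncations of the same objects. Their Loewy length is at most $n(n-1)+1$, whatever the number of sites.
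\end{abstract}

\maketitle
\tableofcontents

\begin{center}{\scshape List of common symbols}\end{center}
\begin{center}
\begin{tabular}{rl}
$\Phi$, $\nu$, $W$ & a root system, its number of positive roots, its affine Weyl group (section \ref{sec:main})\\
$A,B,C$ and $\prec$ & alcoves and their orientation (section \ref{sec:main})\\
$\Lambda$, $\nu_\Lambda$ & a $W$-orbit of points, the number of hyperplanes through each (section \ref{sec:main})\\
$m_i(y,x)$ & the multiplicities in the Loewy layers (section \ref{sec:main})\\
$\sW(\mu)$, $\mathsf F(\mu)$ & Wakimoto and Fock modules (sections \ref{sec:main} and \ref{sec:wak})\\
$\sH_N$, $\sC(a,b)$ & the affine Hecke algebra and its spin chains (sections \ref{sec:main} and \ref{sec:chain})\\
$\sE$, $\sE_S$ & an algebra of extensions and its deformation (sections \ref{sec:hyp} and \ref{sec:def})\\
$\sX(A,C)$, $\sX_y$ & hyperbolic localization as a functor and as an $\sE$-module (section \ref{sec:hyp})
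\end{tabular}
\end{center}

\section{Introduction}

A reducible Verma module over $\mathfrak{sl}_2$ and its dual have the same two composition factors, glued in opposite directions. For the Virasoro algebra there is a third module with the character of a Verma module, namely the Fock module of a free boson. Feigin and Fuchs \cite{FF} determined its structure. In the blocks of the minimal models it has infinitely many composition factors, like the Verma module, but these fit in only three semisimple layers. This fact underlies the Coulomb gas construction of minimal and logarithmic models.

The same pattern appears on the lattice. The twisted periodic XXZ chain of Pasquier and Saleur \cite{PS} is a module over the affine Temperley--Lieb algebra. Pinet and Saint-Aubin \cite{PSA} proved that it has the composition factors of a cellular module of Graham and Lehrer \cite{GL}, and that at a root of unity these factors fill at most three layers. They pointed out the likeness with the modules of Feigin and Fuchs, and presented it as part of a link between lattice algebras and conformal field theory that remains to be understood (see also \cite{GJSV}).

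Both families exist in every rank. In the continuum they are the Wakimoto modules over affine Lie algebras \cite{FFr} and the Fock modules over principal W-algebras. On the lattice they are the twisted $U_q\mathfrak{sl}_n$ chains, on which the affine Hecke algebra acts. The goal of this article is to determine their Loewy series. The rank one methods do not extend, since they rest on the absence of multiplicities. For $\widehat{\mathfrak{sl}}_2$ the structure of Wakimoto modules was found in \cite{BF,Fr92}. In higher rank one knows their characters, the intertwiners and resolutions that they form \cite{BMP,Ar14}, and their description as limits of twisted Verma modules \cite{Ar14}. We know of no description of their radical or socle series in higher rank.

Three other lines of work are close to ours. Andersen and Kaneda \cite{AK} expressed the Loewy series of baby Verma modules through periodic polynomials. Fujita and Hernandez \cite{FH} studied filtrations on arbitrarily ordered tensor products of fundamental modules over quantum loop algebras, for generic $q$. Finally, generalized blob algebras were related to Soergel bimodules in \cite{LP,BCH}.

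Our main tool is a graded module built from the cohomology of semi-infinite orbits in an affine flag variety. The key new statement is that this module is generated in a single degree. We then recognize it, both in category $\mathcal O$ and on the lattice, by deforming the parameters and looking only at generic points of the resonance hyperplanes. This way of reducing to rank one goes back to \cite{AJS} and was developed for Kac--Moody algebras by Fiebig \cite{Fi06,Fi08}.

Section \ref{sec:main} states the results. Section \ref{sec:hyp} constructs the graded module and finds its Loewy series, and section \ref{sec:def} gives the criterion that identifies it. Sections \ref{sec:wak} and \ref{sec:chain} apply this criterion to the Wakimoto and Fock modules and to the spin chains. The concluding remarks list the cases that are left open. Appendix \ref{app:fold} proves a bound on degrees.

\section{The main results}\label{sec:main}

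The three theorems of this section share one family of multiplicities, which we define first.

Let $\Phi$ be a finite reduced root system with positive roots $\Phi^+$, and set $\nu=|\Phi^+|$. The hyperplanes $\langle\alpha,\cdot\rangle=k$, with $\alpha\in\Phi^+$ and $k\in\Z$, cut a Euclidean space $E$ into alcoves. The positive side of such a hyperplane is the side where $\langle\alpha,\cdot\rangle>k$. The reflections in the hyperplanes generate the affine Weyl group $W$. Its simple reflections are those in the walls of the fundamental alcove $A^+$, and it acts on the right on alcoves by $(uA^+)w=uwA^+$. If two alcoves, or two points, are exchanged by a reflection, we write $C\prec C'$ when $C'$ is on the positive side of its hyperplane.

Let $\mathcal H$ be the Hecke algebra of $W$ over $\Z[v^{\pm1}]$, with standard basis $H_w$ and Kazhdan--Lusztig basis $b_w\in H_w+\sum_{z<w}v\Z[v]H_z$. Lusztig's \emph{periodic module} \cite{Lu80,So97} is the right $\mathcal H$-module with basis the alcoves and action
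\begin{equation}\label{eq:per}
C\cdot b_s=\begin{cases}Cs+vC&\text{if }C\prec Cs,\\ Cs+v^{-1}C&\text{if }Cs\prec C.\end{cases}
\end{equation}

Fix an alcove $A$ and a $W$-orbit $\Lambda\subset E$. Let $\nu_\Lambda$ be the number of hyperplanes through a point of $\Lambda$. For $y\in\Lambda$, let $\hat y$ be the alcove that has $y$ in its closure and lies on the positive side of all hyperplanes through $y$. For $x\in\Lambda$, let $\bar x$ be the longest element of $W$ such that the closure of $A\bar x$ contains $x$. Set
\begin{equation}\label{eq:m}
m_i(y,x)=\text{the coefficient of }v^{\,i-\nu}\,\hat y\text{ in }A\cdot b_{\bar x}.
\end{equation}

\begin{definition}
Consider a category with simple objects $\sL(x)$, $x\in\Lambda$. An object has \emph{shape $(A,y)$} if its radical and socle filtrations coincide, if they have exactly $2\nu-\nu_\Lambda+1$ layers, and if the $i$-th layer, counted from $i=0$ at the top, is $\bigoplus_{x\in\Lambda}\sL(x)^{\oplus m_i(y,x)}$.
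\end{definition}

For example, let $\Phi$ be of type $A_1$, let $s_1$ and $s_0$ be the finite and affine simple reflections, and take $y$ inside $A=A^+$. The coefficient of $A$ in $A\cdot b_w$ is $v^{-1}$ if the reduced word of $w$ begins and ends with $s_1$. It is $v$ if the word begins and ends with $s_0$, and $1$ otherwise. These are the three layers of \cite{FF} and \cite{PSA}.

\medskip
We now turn to affine Lie algebras. Let $\mathfrak g$ be a simple Lie algebra with Cartan subalgebra $\mathfrak h$ and dual Coxeter number $h^\vee$. Let $\widehat{\mathfrak g}=\widehat{\mathfrak n}_-\oplus\widehat{\mathfrak h}\oplus\widehat{\mathfrak n}_+$ be its untwisted affinization. Each Borel subalgebra $\mathfrak b\supset\mathfrak h$ and each weight $\mu\in\widehat{\mathfrak h}^*$ give a Wakimoto module $\sW(\mu)$ of highest weight $\mu$ \cite{FFr}. We assume that the level $k$ of $\mu$ satisfies $k+h^\vee\in\mathbb Q_{>0}$.

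A real root $\alpha$ is \emph{integral} if $\langle\mu+\rho,\alpha^\vee\rangle\in\Z$. Let $E$ be the real affine space through $\mu+\rho$ directed by the integral roots, taken modulo the imaginary root. Since $k$ is rational, the hyperplanes $\alpha^\vee=0$ of the integral roots form the arrangement of an affine Weyl group $W$. Its root system $\Phi$ is, up to rescaling, the set of finite parts of the integral roots. We take for $\Phi^+$ the directions given by roots of $\mathfrak b$, for $A$ the alcove where all positive integral coroots are positive, and for $\Lambda$ the orbit of $\mu+\rho$. The simple objects of the block of $\mu$ in category $\mathcal O$ are the $\sL(x)$, $x\in\Lambda$, of highest weight $x-\rho$. (The component along the imaginary root is fixed by the Casimir operator.)

\begin{theorem}\label{thm:wak}
If $k+h^\vee\in\mathbb Q_{>0}$, every Wakimoto module $\sW(\mu)$ of level $k$ has shape $(A,\mu+\rho)$. In particular, its Loewy length is at most $\dim\mathfrak g-\dim\mathfrak h+1$.
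\end{theorem}

Let $\mathcal W$ be the principal W-algebra of $\mathfrak g$ at level $k$. The Miura map makes every Fock module of the Heisenberg algebra of $\mathfrak h$ into a $\mathcal W$-module. We denote by $\mathsf F(\mu)$ the one obtained by quantum Drinfeld--Sokolov reduction from $\sW(\mu)$, with $\mathfrak b$ the negative Borel subalgebra (see subsection \ref{sub:fock}). The weight $\mu$ is \emph{non-degenerate} if no root of $\mathfrak g$ is integral. In that case the reductions of the $\sL(x)$, $x\in\Lambda$, are pairwise non-isomorphic simple $\mathcal W$-modules.

\begin{theorem}\label{thm:fock}
If $k+h^\vee\in\mathbb Q_{>0}$ and $\mu$ is non-degenerate, the Fock module $\mathsf F(\mu)$ has shape $(A,\mu+\rho)$.
\end{theorem}

The blocks of the minimal models are those of the non-degenerate admissible weights. For them $\nu_\Lambda=0$ and $\nu$ is the number of positive roots of $\mathfrak g$. The corresponding Fock modules thus have three layers for the Virasoro algebra, seven for $\mathcal W_3$, and $n(n-1)+1$ for $\mathcal W_n$.

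\medskip
The last theorem is about the lattice. Let $p=q^2$ be a root of unity of order $\ell\geq2$. The affine Hecke algebra $\sH_N$ is generated by $T_1,\dots,T_{N-1}$ and commuting invertible elements $Y_1,\dots,Y_N$. The $T_k$ satisfy the braid relations and $(T_k-p)(T_k+1)=0$. Moreover $T_kY_kT_k=pY_{k+1}$, and $T_k$ commutes with $Y_j$ for $j\neq k,k+1$.

For integers $\alpha\leq\beta$, the \emph{segment} $[\alpha,\beta)$ is the one-dimensional $\sH_{\beta-\alpha}$-module with $T_k=p$ and $Y_k=p^{\alpha+k-1}$. Let $a,b\in\Z^n$ satisfy $b\geq a$, that is, $b_i\geq a_i$ for all $i$. With $N=\sum_i(b_i-a_i)$, the \emph{spin chain} is the induced module
\[
\sC(a,b)=\mathrm{Ind}^{\sH_N}\bigl([a_1,b_1)\boxtimes\dots\boxtimes[a_n,b_n)\bigr).
\]
It is the weight space of $(\C^n)^{\otimes N}$ with $b_i-a_i$ spins of colour $i$. The $T_k$ act on it by the $R$-matrix of $U_q\mathfrak{sl}_n$, and the twists of the periodic boundary condition are fixed by the $p^{a_i}$. For $n=2$ these are the resonant XXZ modules of \cite{PSA}.

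Take $E=\mathbb R^n/\mathbb R\mathbf 1$, where $\mathbf 1=(1,\dots,1)$, with the hyperplanes $x_j-x_i\in\ell\Z$. For $i<j$, the positive side is the one where $x_j-x_i$ is larger. Thus $\nu=n(n-1)/2$. Let $\Lambda\subset\Z^n$ be the orbit of $b$, and let $A$ be an alcove with $a$ in its closure.

\begin{theorem}\label{thm:chain}
(a) Every chain $\sC(a,b)$ has a filtration with at most $n(n-1)+1-\nu_\Lambda$ layers, all semisimple.

\noindent Suppose now that $\ell>n$ and that the $a_i$ are distinct modulo $\ell$.

\noindent(b) The $i$-th layer is $\bigoplus_{x}\sL(a,x)^{\oplus m_i(b,x)}$. The sum is over the $x\in\Lambda$ with $x\geq a$, and the $\sL(a,x)$ are pairwise non-isomorphic simple modules that depend only on $a$ and $x$.

\noindent(c) Fix $x\in\Lambda$. For all large integers $c$, the chain $\sC(a,b+c\mathbf 1)$ has Loewy length exactly $n(n-1)+1-\nu_\Lambda$. Moreover $\sL(a,x+c\mathbf 1)$ has multiplicity $m_i(b,x)$ in the $i$-th layer of both its radical and its socle filtration.
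\end{theorem}

Replacing $b$ by $b+c\mathbf 1$ adds $c$ spins of each colour. Part (c) therefore says that the Loewy series of long chains converge to those of theorems \ref{thm:wak} and \ref{thm:fock}. The restriction to large $c$ is needed: already for $n=2$, a short chain may lack the factors of the top or bottom layer \cite{PSA}.

\section{Hyperbolic localization as a module}\label{sec:hyp}

This section builds a graded module $\sX_y$ of shape $(A,y)$. All sheaves have complex coefficients.

\subsection{The affine flag variety and its algebra of extensions}

Let $G$ be the simply connected group with root system $\Phi$ and let $T$ be a maximal torus. The torus $\hT=T\times\C^\times$, whose second factor rotates loops, acts on the affine flag variety $\Fl$. Its fixed points are the alcoves. Two of them are joined by a $\hT$-stable curve exactly when they are exchanged by a reflection $t$. The torus acts on this curve through the affine root $\alpha_t$ that vanishes on the hyperplane of $t$. The stabilizer of an alcove $A$ is an Iwahori subgroup $I_A$.

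For $w\in W$, let $\IC_w$ be the intersection complex of the closure of the $I_{A^+}$-orbit of $A^+w$. Let $\mathcal S$ be the category of finite sums of shifts of these complexes, with morphisms equivariant under $I_{A^+}\rtimes\C^\times$. It is stable under the convolution $*$, and $\IC_w\mapsto b_w$ identifies its split Grothendieck ring with $\mathcal H$. We shall use two standard facts.
\begin{itemize}
\item Convolution with $\IC_s$, on either side, is self-adjoint, with a unit of degree $0$.
\item If $ws>w$, then $\IC_w*\IC_s$ is a sum of unshifted intersection complexes. The same holds for $\IC_s*\IC_w$ if $sw>w$.
\end{itemize}
If $A=uA^+$ and $\cF\in\mathcal S$, we write $\cF^A$ for the translate of $\cF$ by a representative of $u$.

The orbit $\Lambda$ is the set of fixed points of a partial affine flag variety $\Fl_\Lambda$. The projection $\pi:\Fl\to\Fl_\Lambda$ has for fibres flag varieties of dimension $\nu_\Lambda$. For $x\in\Lambda$, let $\IC_x$ be the intersection complex of the closure of the $I_A$-orbit of $x$. Then $\pi^*\IC_x[\nu_\Lambda]=\IC^A_{\bar x}$. We write $<$ for the closure order on $\Lambda$. If a reflection $t$ does not fix $y$, then $y<ty$ means that $y$ and $A$ are on the same side of its hyperplane. Set
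\[
\sE=\bigoplus_{x,x'\in\Lambda}\Ext^\bullet(\IC_x,\IC_{x'}),
\]
where the extensions are taken in the non-equivariant derived category.

\begin{proposition}[\cite{BGS}, see also \cite{SVV}]\label{prop:koszul}
The algebra $\sE$ is non-negatively graded, and its part of degree $0$ is spanned by the identity morphisms. It is generated in degrees $0$ and $1$.
\end{proposition}

Indeed, the subalgebra attached to any finite closed union of orbits is a Koszul ring \cite[\S4.4 and \S2.10]{BGS}.

An $\sE$-module is a sum $M=\bigoplus_{x}M_x$ of finite-dimensional spaces with an action of $\sE$. The simple modules $\sL(x)$ are one-dimensional. Verdier duality is an anti-automorphism of $\sE$, so $M^*=\bigoplus_x M_x^*$ is again a module. Proposition \ref{prop:koszul} has the following consequence. If a graded module is generated by its part of lowest degree, then its radical filtration is the filtration by degree. If its dual has this property, then its socle filtration is the filtration by degree.

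\subsection{Semi-infinite orbits}

Choose a regular cocharacter of $T$ such that, on the curve joining alcoves $C\prec C'$, the generic point flows to $C$. Let $S_C\subset\Fl$ be the set attracted to $C$. The $S_C$ are the orbits of the loop group $LU$ of a maximal unipotent subgroup $U\subset G$.

Let $\delta(A,C)$ count the hyperplanes that separate $A$ from $C$, with sign $+1$ if $C$ is on the negative side and $-1$ otherwise. The boundary of $S_C$ is covered by sets $S_B$ with $\delta(C,B)<0$. For $\cF\in\mathcal S$, define
\[
\sX^i(A,C)(\cF)=H_c^{\,i+\delta(A,C)}(S_C,\cF^A).
\]
This is a graded functor of $\cF$.

The complex $\IC_w$ is a summand of the direct image of the constant sheaf on a Bott--Samelson variety, shifted by the length $|w|$. In that variety the preimage of $S_C$ is a union of Bia\l ynicki-Birula cells. Hence
\begin{equation}\label{eq:parity}
H_c^k(S_C,\IC_w^A)=0\quad\text{unless }k\equiv|w|\bmod2.
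\end{equation}

The next lemma is the analogue for $\Fl$ of the tensor property of weight functors in \cite{MV}.

\begin{lemma}\label{lem:conv}
The space $\sX(A,C)(\cF*\cG)$ has a finite filtration, natural in $\cF$ and $\cG$, whose associated graded is
\[
\bigoplus_B\sX(A,B)(\cF)\otimes\sX(B,C)(\cG).
\]
The terms with the smallest $\delta(A,B)$ form a quotient.
\end{lemma}

\begin{proof}
The complex $(\cF*\cG)^A$ is the direct image, under the second projection, of a twisted product of $\cF^A$ and $\cG$ on $\Fl\times\Fl$. The preimage of $S_C$ is the union of the pieces $S_B\times S_C$.

A subgroup of $LU$ acts simply transitively on $S_B$, and it preserves $S_C$. The map $(gB,u)\mapsto(gB,gu)$, for $g$ in this subgroup, identifies the twisted product on $S_B\times S_C$ with $\cF^A\boxtimes\cG^B$. By the K\"unneth formula this piece contributes $\sX(A,B)(\cF)\otimes\sX(B,C)(\cG)$. The degrees agree because $\delta$ is additive.

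Filter the pieces by $\delta(A,B)$. The smallest value that contributes gives a closed subset of the support. By \eqref{eq:parity}, all connecting maps vanish.
\end{proof}

We call an alcove $C$ \emph{highest} in a finite set of alcoves if $\delta(C,B)>0$ for the other elements $B$ of the set.

\begin{corollary}\label{cor:conv}
(a) We have $\sum_{C,i}\dim\sX^i(A,C)(\IC_w)\,v^i\,C=A\cdot b_w$. Moreover $\sX^i(A,C)(\IC_w)=0$ for $i<-\nu$.

\noindent(b) There are natural surjections of degree $0$
\begin{align*}
\sX(A,C)(\cF*\IC_s)&\to\sX(A,Cs)(\cF)&&\text{if }C\prec Cs,\\
\sX(A,C)(\IC_s*\cF)&\to\sX(As,C)(\cF)&&\text{if }A\prec As.
\end{align*}

\noindent(c) Let $W_J$ be a finite standard parabolic subgroup with longest element $w_J$. Let $\varepsilon:\IC_{w_J}\to\IC_e[|w_J|]$ be the restriction to the base point. If $C$ is highest in $CW_J$, then $\mathrm{id}_\cF*\varepsilon$ induces a surjection on $\sX(A,C)$. If $A$ is highest in $AW_J$, so does $\varepsilon*\mathrm{id}_\cF$.
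\end{corollary}

\begin{proof}
The complex $\IC_s^A$ is the shifted constant sheaf on the curve joining $A$ to $As$. This curve is the union of an affine line attracted to the lower alcove and of the upper alcove itself. So $\sX(A,As)(\IC_s)$ is a line in degree $0$, and $\sX(A,A)(\IC_s)$ is a line in degree $1$ if $A\prec As$ and in degree $-1$ otherwise. This is \eqref{eq:per}, and lemma \ref{lem:conv} extends the formula of (a) to all $w$. The vanishing in (a) is then lemma \ref{lem:fold}.

In (b), the filtration of lemma \ref{lem:conv} has two terms. The quotient is the term $B=Cs$ in the first case and $B=As$ in the second.

In (c), the map $\mathrm{id}_\cF*\varepsilon$ respects the filtrations, and its target has only the term $B=C$. The support of $\IC_{w_J}^C$ meets $S_C$ in the single point $C$, since $C$ is highest. Hence $\sX(C,C)(\varepsilon)$ is an isomorphism, and the map is onto. The other side is treated in the same way, with the term $B=A$.
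\end{proof}

\subsection{The head}

The following proposition is the main step of the paper.

\begin{proposition}\label{prop:head}
For all alcoves $A,C$ and all $\cF\in\mathcal S$, the space $\sX(A,C)(\cF)$ is spanned by the vectors $f(m)$, where $f\in\Ext^\bullet(\IC_w,\cF)$ and $m\in\sX^{-\nu}(A,C)(\IC_w)$ for some $w\in W$.
\end{proposition}

\begin{proof}
Call the pair $(A,C)$ \emph{good} if the statement holds for all $\cF$. The proof has three steps.

\medskip\noindent{\bf\itshape Step 1: translates of $A^+$.} Suppose $A=A^++o$ and $C=A^++o'$, with $o$ and $o'$ in the coroot lattice. Let $W_0$ be the finite Weyl group and $w_0$ its longest element. Then $A$ and $C$ are highest in $AW_0$ and $CW_0$. By corollary \ref{cor:conv}(c), the morphism $\varepsilon*\mathrm{id}*\varepsilon$ induces a surjection
\[
\sX(A,C)(\IC_{w_0}*\cF*\IC_{w_0})\to\sX(A,C)(\cF).
\]

The complex on the left is a sum of shifts of $\IC_w$ with $w$ longest in $W_0wW_0$. Such an $\IC_w$ is the pullback, shifted by $\nu$, of the intersection complex of a spherical orbit $\mathrm{Gr}^\lambda$ in the affine Grassmannian. The set $S_C$ maps isomorphically onto a semi-infinite orbit of the Grassmannian.

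Mirkovi\'c and Vilonen \cite{MV} proved that the compactly supported cohomology of this intersection complex along this orbit lies in the single degree $\delta(A,C)$. Its dimension is the multiplicity of the weight $o'-o$ in the simple module $V_\lambda$ of the Langlands dual group. Therefore $\sX(A,C)(\IC_w)$ is concentrated in degree $-\nu$, and $(A,C)$ is good.

\medskip\noindent{\bf\itshape Step 2: crossing a wall upwards.} Suppose that $(A,C)$ is good and that $C\prec Cs$. We show that $(A,Cs)$ is good.

We first claim that $\sX^{-\nu}(A,C)(\IC_w)\neq0$ forces $ws>w$. Let $c_B$ be the coefficient of $B$ in $A\cdot b_w$. If $ws<w$, then $b_wb_s=(v+v^{-1})b_w$. Comparing coefficients of $C$ with \eqref{eq:per} gives $vc_C+c_{Cs}=(v+v^{-1})c_C$, that is, $c_{Cs}=v^{-1}c_C$. A term $v^{-\nu}$ in $c_C$ would then give a term $v^{-\nu-1}$ in $c_{Cs}$. This contradicts corollary \ref{cor:conv}(a).

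Let $P_\cF:\sX(A,C)(\cF*\IC_s)\to\sX(A,Cs)(\cF)$ be the surjection of corollary \ref{cor:conv}(b). Its source is spanned by vectors $f(m)$ with $f:\IC_w\to\cF*\IC_s$ and $0\neq m\in\sX^{-\nu}(A,C)(\IC_w)$. By adjunction, $f=(g*\mathrm{id})\circ\eta$. Here $g:\IC_w*\IC_s\to\cF$, and $\eta:\IC_w\to\IC_w*\IC_s*\IC_s$ is the unit. Naturality of $P$ gives
\[
P_\cF(f(m))=g(m'),\qquad m'=P_{\IC_w*\IC_s}(\eta(m))\in\sX^{-\nu}(A,Cs)(\IC_w*\IC_s).
\]
By the claim, $\IC_w*\IC_s$ is a sum of unshifted intersection complexes. So $g(m')$ is a sum of vectors of the required form, and $(A,Cs)$ is good.

Suppose instead that $A\prec As$. If $sw<w$, then $A\cdot b_sb_w=(v+v^{-1})A\cdot b_w$ gives $As\cdot b_w=v^{-1}A\cdot b_w$. Hence $\sX^{-\nu}(A,C)(\IC_w)\neq0$ forces $sw>w$. The argument above, with convolution on the left and the second surjection of corollary \ref{cor:conv}(b), shows that $(As,C)$ is good.

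\medskip\noindent{\bf\itshape Step 3: all pairs.} Any alcove lies in the translate of the dominant chamber by some $o$ in the coroot lattice. A minimal gallery from $A^++o$ to this alcove crosses every wall upwards. So every pair is reached from a pair of step 1 by the moves of step 2.
\end{proof}

\subsection{Duality and the Loewy series}

Replacing $\Phi^+$ by $-\Phi^+$ reverses the flow and the sign of $\delta$. Let $\sX_{\mathrm{op}}$ be the resulting functors. Braden's theorem \cite{Br} identifies compactly supported cohomology along the attracting set with cohomology with supports in the repelling set. With Verdier duality $\mathbb D$, it gives natural isomorphisms
\begin{equation}\label{eq:braden}
\sX^i(A,C)(\cF)^*\simeq\sX_{\mathrm{op}}^{-i}(A,C)(\mathbb D\cF).
\end{equation}

For $y\in\Lambda$, the map $\pi$ sends $S_{\hat y}$ isomorphically onto the set $S_y\subset\Fl_\Lambda$ attracted to $y$. Define the graded $\sE$-module
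\[
\sX_y=\bigoplus_{x\in\Lambda}\sX(A,\hat y)(\IC_{\bar x}).
\]
Up to a shift, it is $\bigoplus_xH_c^\bullet(S_y,\IC_x)$. It is non-zero because its component at $x=y$ is a line.

\begin{theorem}\label{thm:X}
The module $\sX_y$ is generated in degree $-\nu$, and its dual is generated in degree $-(\nu-\nu_\Lambda)$. Consequently $\sX_y$ has shape $(A,y)$, and its Loewy layers are its graded pieces.
\end{theorem}

\begin{proof}
Let $W_J$ be the type of $\Lambda$, so that $\hat y$ is highest in $\hat yW_J$. We first check that $\sX^{-\nu}(A,\hat y)(\IC_w)$ vanishes unless $w=\bar x$ for some $x\in\Lambda$. By corollary \ref{cor:conv}(c), this space is in the image of $\sX(A,\hat y)(\IC_w*\IC_{w_J})$. The complex $\IC_w*\IC_{w_J}$ is a sum of shifts of the $\IC_{\bar x}$. The spaces $\sX(A,\hat y)(\IC_{\bar x})$ vanish below degree $-\nu$, and extensions have non-negative degrees. So only morphisms $\IC_{\bar x}\to\IC_w$ of degree $0$ contribute, and these exist only if $w=\bar x$.

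By proposition \ref{prop:head}, $\sX_y$ is thus generated in degree $-\nu$ under the extensions between the $\pi^*\IC_x$. By the Leray--Hirsch theorem, these extensions are spanned by products $c\cup\pi^*g$ with $c\in H^\bullet(\Fl)$ and $g\in\sE$. The intersection of $S_{\hat y}$ with a Schubert variety is contractible or empty, so classes $c$ of positive degree act by zero. Hence $\sX_y$ is generated in degree $-\nu$ as an $\sE$-module.

Let $\check y$ be the alcove opposite to $\hat y$ at $y$. The map $S_{\check y}\to S_y$ is an affine bundle of rank $\nu_\Lambda$, and $\delta(\hat y,\check y)=\nu_\Lambda$. So $\bigoplus_x\sX(A,\check y)(\IC_{\bar x})$ is $\sX_y$ with all degrees raised by $\nu_\Lambda$. By \eqref{eq:braden}, its dual is the module attached to $y$ for the system $-\Phi^+$, which is generated in degree $-\nu$ by the first part. This proves the second assertion.

The radical and socle filtrations are therefore both the filtration by degree. The extreme degrees $-\nu$ and $\nu-\nu_\Lambda$ occur. The intermediate ones occur because $\sE$ is generated in degrees $0$ and $1$. The multiplicities are given by corollary \ref{cor:conv}(a).
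\end{proof}

\section{Reduction to rank one}\label{sec:def}

This section gives a criterion for recognizing $\sX_y$ among all modules with the same composition factors.

Let $S$ be the localization, or the completion, at the origin of a polynomial ring obtained by adding variables to $H^\bullet_{\hT}(\mathrm{pt})$. Let $K$ be its field of fractions. For a subset $\Lambda'\subset\Lambda$, set
\[
\sE'_S=\bigoplus_{x,x'\in\Lambda'}\Ext^\bullet_{\hT}(\IC_x,\IC_{x'})\otimes_{H^\bullet_{\hT}(\mathrm{pt})}S,
\]
and write $\sE_S$ when $\Lambda'=\Lambda$. By parity, this algebra is free over $S$ and specializes at the closed point to the corresponding part of $\sE$.

By the localization theorem, the algebra becomes semisimple over $K$. Its simple modules are the non-zero spaces $\bigoplus_{x\in\Lambda'}H^\bullet_{\hT}(\{y\},\IC_x)\otimes K$, with $y\in\Lambda$. A \emph{form of $y$} is an $\sE'_S$-module whose components are free of finite rank over $S$ and which becomes the simple module attached to $y$ over $K$. By \eqref{eq:parity},
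\[
\sX_{y,S}=\bigoplus_{x\in\Lambda'}H^\bullet_{c,\hT}(S_y,\IC_x)\otimes S
\]
is a form of $y$. It specializes to $\bigoplus_{x\in\Lambda'}(\sX_y)_x$.

The \emph{reduction} of a form at a reflection $t$ is its base change to the residue field of the prime $(\alpha_t)$. We say that $t$ is \emph{active} for $y$ if the reductions at $t$ of the forms of $y$ are not simple.

\begin{lemma}\label{lem:test}
(a) If $t$ is active for $y$, then $y<ty$, and the reduction of a form of $y$ has length two. One of its factors is the reduction of any form of $ty$. This factor is either a submodule or a quotient, but not both.

\noindent(b) For $\sX_{y,S}$, this factor is a submodule if and only if $y\prec ty$.

\noindent(c) Suppose that $\Lambda'$ is finite or contains $y$. If a form of $y$ satisfies the rule of (b) at every active $t$, then it is isomorphic to $\sX_{y,S}$.
\end{lemma}

\begin{proof}
Let $\fp$ be a prime of $S$ of height one. If $\fp$ contains no $\alpha_t$, then after localization at $\fp$ every $\IC_x$ is isomorphic to a sum of skyscraper sheaves at fixed points. All forms of $y$ are then proportional at $\fp$.

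Now let $\fp=(\alpha_t)$. The fixed locus of the connected kernel of $\alpha_t$ is a disjoint union of points and of curves joining $x$ to $tx$. After localization at $\fp$, restriction to this locus changes neither the equivariant extensions nor $H_{c,\hT}(S_y,-)$. If $ty=y$, the point $y$ is isolated in this locus and we are in the previous situation.

Otherwise, consider the curve through $y$ and $ty$. The fixed loci in Bott--Samelson varieties are smooth and projective. By the localization and decomposition theorems, each $\IC_x$ therefore becomes on this curve a sum of shifts of two sheaves. These are the constant sheaf $\mathcal C$ and the skyscraper sheaf $\mathcal D$ at the smaller of $y$ and $ty$.

If $ty<y$, or if only one of $\mathcal C$ and $\mathcal D$ occurs for $x\in\Lambda'$, then at most one of the sheaves that occur has a non-zero stalk at $y$. Again all forms of $y$ are proportional at $\fp$, and $t$ is not active.

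In the remaining case, $y<ty$ and both sheaves occur. The morphisms between them are generated by the Gysin map $\mathcal D\to\mathcal C$ and the restriction $\mathcal C\to\mathcal D$, whose composite is $\alpha_t$ up to a unit. At $\fp$, a form $F$ of $y$ amounts to two free modules of rank one with maps
\[
F(\mathcal D)\to F(\mathcal C)\to F(\mathcal D)
\]
whose composite is a uniformizer. Exactly one of the two maps is an isomorphism, and this choice determines $F_\fp$ up to a scalar. A form of $ty$ has rank one on $\mathcal C$ and vanishes on $\mathcal D$. Its reduction is a submodule of that of $F$ if the first map is an isomorphism, and a quotient if the second is. This proves (a).

If $y\prec ty$, then $S_y$ meets the curve in an affine line, and the Gysin map is an isomorphism on its compactly supported cohomology. If $ty\prec y$, then $S_y$ meets the curve in the point $y$, and the restriction is an isomorphism. This proves (b).

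For (c), embed the given form and $\sX_{y,S}$ in the same simple module over $K$. By the above, their localizations are proportional at every $\fp$. If $y\in\Lambda'$, rescale one form so that the components at $y$, which have rank one, coincide. If $\Lambda'$ is finite, the localizations already agree at all but finitely many primes, and we rescale using the fact that $S$ is factorial. In both cases the localizations now agree at every $\fp$. A free $S$-module is the intersection of these localizations, so the two forms are equal.
\end{proof}

\section{The structure of the Wakimoto and Fock modules}\label{sec:wak}

\subsection{Wakimoto modules}

We keep the notation of theorem \ref{thm:wak}. The span of the integral coroots in $\widehat{\mathfrak h}$ is the space of affine functions on $E$, and so is $H^2_{\hT}(\mathrm{pt})$. Under this identification, $\alpha_t$ is proportional to the coroot of the reflection $t$.

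Let $S$ be the localization of the symmetric algebra of $\widehat{\mathfrak h}$ at the origin. In the deformed category $\mathcal O$ over $S$, all weights are shifted by the tautological weight $\widehat{\mathfrak h}\to S$. Since $k+h^\vee>0$, the block of $\mu$ has projective covers $\mathsf P_S(x)$, $x\in\Lambda$, with finite Verma flags.

\begin{theorem}[\cite{Fi06,Fi08,BM}, see also \cite{SVV}]\label{thm:fiebig}
The algebra of morphisms between the $\mathsf P_S(x)$, $x\in\Lambda$, is isomorphic over $S$ to $\sE_S$, with $\mathsf P_S(x)$ corresponding to $\IC_x$.
\end{theorem}

Indeed, Fiebig identifies the projective modules of a non-critical block with the Braden--MacPherson sheaves on its moment graph. This graph is that of $\Fl_\Lambda$, and the sheaves compute its equivariant intersection cohomology \cite{BM}.

Using Verdier duality to exchange left and right modules, we obtain an exact functor
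\[
M\mapsto\bigoplus_x\mathrm{Hom}(\mathsf P_S(x),M)
\]
from the deformed block to $\sE_S$-modules. It commutes with base change. Over any residue field of $S$, it identifies the submodules of $M$ with those of its image. The Verma module of highest weight $y-\rho$ is sent to a form of $y$: the multiplicities of the Verma modules in the $\mathsf P_S(x)$ are unitriangular, as are the ranks of the stalks of the $\IC_x$.

Let $\mathfrak n$ be the nilradical of $\mathfrak b$, and write $L\mathfrak b$ and $L\mathfrak n$ for the loop algebras. We use the following properties of Wakimoto modules, which hold for all weights \cite{FFr,Ar14}.
\begin{itemize}
\item[(W1)] They depend polynomially on $\mu$, and $\sW(\mu)$ has the character of the Verma module $\sM(\mu)$.
\item[(W2)] The module $\sW(\mu)$ is free over $U(L\mathfrak b\cap\widehat{\mathfrak n}_-)$ and cofree over $U(L\mathfrak n\cap\widehat{\mathfrak n}_+)$.
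\end{itemize}
Let $\Gamma$ be the monoid generated by the roots of $\mathfrak b$. Comparing characters in (W1) and (W2) gives two constraints, which are used in the same way in \cite[\S6.3]{Fr07}. Modulo the imaginary root,
\begin{equation}\label{eq:cones}
\begin{aligned}
&\text{the weights of }\sW(\mu)/\widehat{\mathfrak n}_-\sW(\mu)\text{ lie in }\mu-\Gamma,\\
&\text{the weights of }\sW(\mu)^{\widehat{\mathfrak n}_+}\text{ lie in }\mu+\Gamma.
\end{aligned}
\end{equation}

\begin{proof}[Proof (theorem \ref{thm:wak})]
Set $y=\mu+\rho$. By (W1) there is a deformed Wakimoto module over $S$, with free weight spaces. Over $K$ it is isomorphic to the Verma module, since the latter is simple. It therefore gives a form of $y$.

Let $t$ be active for $y$. By lemma \ref{lem:test}(a), the reduction at $t$ has length two, and one of its factors has highest weight $ty-\rho$, shifted by the tautological weight.

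If $y\prec ty$, the finite part of $ty-y$ is a positive multiple of a root of $\mathfrak b$. The first line of \eqref{eq:cones}, applied over the residue field, shows that this factor is not a quotient. So it is a submodule. If $ty\prec y$, the finite part is a negative multiple of such a root. The second line of \eqref{eq:cones} then shows that the factor is not a submodule.

By lemma \ref{lem:test}(c), the form is $\sX_{y,S}$. At the closed point, $\sW(\mu)$ thus corresponds to $\sX_y$, and theorem \ref{thm:X} applies. The last assertion holds because $2\nu$ is at most the number of roots of $\mathfrak g$.
\end{proof}

Step 1 of the proof of proposition \ref{prop:head} makes the head explicit in the basic case. The same argument as in theorem \ref{thm:X} shows that only the complexes of that step occur in degree $-\nu$.

\begin{corollary}\label{cor:head}
Suppose that $A=A^+$ and that $\mu+\rho$ lies inside $A^++\xi$, with $\xi$ in the coroot lattice of $\Phi$. For a dominant $\lambda$ in this lattice, let $x_\lambda\in\Lambda$ be the point in the alcove farthest from $A$ among those with a vertex in $W_0\lambda$. Then the head of $\sW(\mu)$ is $\bigoplus_\lambda\sL(x_\lambda)^{\oplus\dim V_\lambda(\xi)}$, where $V_\lambda(\xi)$ is the weight space of weight $\xi$ in $V_\lambda$.
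\end{corollary}

\subsection{Fock modules}\label{sub:fock}

Let $H$ be the ``$-$'' reduction functor of \cite{FKW}. It is the semi-infinite cohomology of $L\mathfrak n$, twisted by a character, where $\mathfrak b$ is now the negative Borel subalgebra.

The module $\sW(\mu)$ is the tensor product of a module over a $\beta\gamma$-system and a Fock module over a Heisenberg algebra. The algebra $L\mathfrak n$ acts only on the first factor, whose cohomology is one-dimensional. So $\mathsf F(\mu)=H(\sW(\mu))$ is a Fock module on which $\mathcal W$ acts by the Miura map \cite{FKW,FBZ}. Every Fock module arises in this way.

Arakawa \cite[\S7]{Ar07} proved the following statements.
\begin{itemize}
\item[(R1)] The functor $H$ is exact on category $\mathcal O$.
\item[(R2)] $H(\sM(\mu))$ is a Verma module over $\mathcal W$. Its highest weight is the orbit of the finite part of $\mu+\rho$ under the Weyl group of $\mathfrak g$.
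\item[(R3)] If the finite part of $\mu$ is antidominant, then $H$ sends the simple quotient of $\sM(\mu)$ to the simple quotient of $H(\sM(\mu))$. Moreover this simple module is contained in every non-zero submodule of $H(\sM(\mu)^\vee)$, where $\sM(\mu)^\vee$ is the dual Verma module.
\end{itemize}
If $\mu$ is non-degenerate, the hypothesis of (R3) holds for every highest weight of its block.

\begin{lemma}\label{lem:DS}
Let $\mu$ be non-degenerate. The simple modules $H(\sL(x))$, $x\in\Lambda$, are pairwise non-isomorphic. Moreover $H$ sends a non-split extension between two of the $\sL(x)$ to a non-split extension.
\end{lemma}

\begin{proof}
Suppose that $H(\sL(x))\simeq H(\sL(x'))$, and write $x'=wx$ with $w\in W$. By (R2), we also have $x'=ux$ for some $u$ in the Weyl group of $\mathfrak g$. The stabilizer of $x$ in the Weyl group of $\widehat{\mathfrak g}$ is generated by reflections, and their roots are integral. Hence $w^{-1}u\in W$, and so $u\in W$.

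Now $u$ fixes the weight of level $k+h^\vee$ with zero finite part. The stabilizer of this weight in $W$ is generated by reflections in integral roots of $\mathfrak g$. There are none, so $u=1$ and $x'=x$.

A non-split extension of two simple modules of $\mathcal O$ is a quotient of a Verma module or a submodule of a dual Verma module. By (R1)--(R3), its image under $H$ has a simple head or a simple socle. It has length two, so it does not split.
\end{proof}

\begin{proof}[Proof (theorem \ref{thm:fock})]
Let $\sW(\mu)=M_0\supset M_1\supset\cdots$ be the filtration of theorem \ref{thm:wak}, with layers $G_i=M_i/M_{i+1}$. The functor $H$ is exact and commutes with direct sums. So the $H(M_i)$ filter $\mathsf F(\mu)$, with semisimple layers that have the stated multiplicities.

Suppose that this is not the socle filtration. Then, for some $i$, the module $H(M_i/M_{i+2})$ has a simple submodule that is not contained in $H(G_{i+1})$. By the first part of lemma \ref{lem:DS}, its image in $H(G_i)$ is $H(L)$ for a simple submodule $L\subset G_i$.

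Let $D$ be the preimage of $L$ in $M_i/M_{i+2}$. The extension $0\to G_{i+1}\to D\to L\to0$ does not split, because $G_{i+1}$ is the socle of $M_i/M_{i+2}$. The weight spaces of $G_{i+1}$ are finite-dimensional, so $G_{i+1}$ is also the product of its simple summands. Hence the pushout of $D$ to one of these summands does not split. But $H(D)$ splits, and so does the image of this pushout under $H$. This contradicts lemma \ref{lem:DS}.

The radical filtration is treated dually. A simple quotient of $H(M_i/M_{i+2})$ that is non-zero on $H(G_{i+1})$ gives a non-split extension of $G_i$ by a simple module, and this extension is split by $H$. Its restriction to some simple summand of $G_i$ again contradicts lemma \ref{lem:DS}.
\end{proof}

\section{The structure of the spin chains as $\sH_N$-modules}\label{sec:chain}

This section proves theorem \ref{thm:chain}. We first realize a quotient of $\sH_N$ as an algebra of extensions, and then apply lemma \ref{lem:test}.

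\subsection{The affine Hecke algebra and lattices}

Let $e_1,\dots,e_n$ be a basis of $\C((\tau))^n$. For $x\in\Z^n$, set $L_x=\bigoplus_i\tau^{x_i}\C[[\tau]]e_i$. In this section $\hT=(\C^\times)^n\times\C^\times$ acts on $\tau^ke_i$ by the character $z_i\tilde p^{\,k}$. Let $S$ be the completed local ring of $\hT$ at the point $\sigma$ where $z_i=1$ and $\tilde p=p$. We identify $S$ with a ring of power series on the Lie algebra of $\hT$. Let $\sH_{N,S}$ be the affine Hecke algebra over $S$ with parameter $\tilde p$.

Let $X$ be the variety of lattices $L\subset L_a$ of colength $N$. Let $\widetilde X$ be the smooth projective variety of chains
\[
L_a=L^0\supset L^1\supset\dots\supset L^N
\]
with one-dimensional quotients. It maps to $X$ by taking the last term.

The lattices fixed by $\sigma$ are those that are graded by the powers of $\tau$ modulo $\ell$. The loop group $SL_n(\C((\tau^\ell)))$ acts on graded lattices, and the stabilizer of $L_x$ is the parahoric subgroup of the point $x\in E$. So the orbit of $L_b$ is $\Fl_\Lambda$. The intersection $X^\sigma\cap\Fl_\Lambda$ is open and closed in $X^\sigma$. It is a closed union of $I_A$-orbits, and its fixed points are the $x\in\Lambda$ with $x\geq a$.

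Let $\mathcal L$ be the direct image of the constant sheaf under $\widetilde X^\sigma\to X^\sigma$, restricted to this part of $X^\sigma$. By the decomposition theorem, it is a sum of shifts of complexes $\IC_x$. Let $\Lambda'$ be the finite set of those $x$ that occur. The algebra $\mathcal E_S=\Ext^\bullet_{\hT}(\mathcal L,\mathcal L)\otimes S$ is Morita equivalent to $\sE'_S$.

\begin{proposition}\label{prop:surj}
There is a surjective morphism of $S$-algebras $\sH_{N,S}\to\mathcal E_S$, under which $Y_k$ acts at each fixed chain by the character of $L^{k-1}/L^k$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the nilpotent cone of $\mathfrak{gl}_N$ and let $\mathrm{St}$ be its Steinberg variety. As in \cite{Lu81}, we describe a lattice $L\in X$ by the action of $\tau$ on $L_a/L$ and the images of the vectors $\tau^{a_i}e_i$. This identifies $X$ with $V/GL_N$, where $V\subset\mathcal N\times(\C^N)^n$ is the open set on which the $n$ vectors generate $\C^N$. The group $GL_N$ acts freely on $V$. In the same way, $Z=\widetilde X\times_X\widetilde X$ is the quotient by $GL_N$ of an open subset of $\mathrm{St}\times(\C^N)^n$.

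The convolution algebra $K^{GL_N\times\C^\times}(\mathrm{St})$ is the affine Hecke algebra \cite{KL,CG}. We normalize this isomorphism so that $Y_k$ is the class of the $k$-th tautological quotient line bundle. Pulling back to $\mathrm{St}\times(\C^N)^n$ is an isomorphism in equivariant $K$-theory of coherent sheaves, and restricting to an open subset is onto. Both maps respect convolution. We thus get a surjection $\sH_{N,S}\to K^{\hT}(Z)\otimes S$.

The components of $\widetilde X^\sigma$ are generalized Bott--Samelson varieties. The fibres of their maps to $X^\sigma$ are paved by affine spaces \cite{dCHL}, and so $Z^\sigma$ is paved as well. The localization and Riemann--Roch theorems \cite[\S5.11]{CG}, \cite{EG} then give an isomorphism of convolution algebras
\[
K^{\hT}(Z)\otimes S\simeq H^{\hT}_\bullet(Z^\sigma)\otimes S,
\]
which sends a line bundle on the diagonal to its Chern character. The right side is the algebra of equivariant self-extensions of the direct image of the constant sheaf on $\widetilde X^\sigma$ \cite[\S8.6]{CG}. The algebra $\mathcal E_S$ is one of its direct factors.
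\end{proof}

\subsection{The chains as forms}

Let $\sC_S(a,b)$ be the $\sH_{N,S}$-module induced from the deformed segments, the $i$-th of which has the $Y$-eigenvalues $z_i\tilde p^{\,a_i},\dots,z_i\tilde p^{\,b_i-1}$. We call this sequence the $i$-th \emph{row}. The module is free over $S$, and its weights are the shuffles of the $n$ rows.

Over $K$ the module $\sC_S(a,b)$ is simple. The simple $\mathcal E_S\otimes K$-module attached to $b$ has a basis indexed by the fixed chains from $L_a$ to $L_b$, so it has the same weights. Simple modules over an affine Hecke algebra are determined by their weights, and the two modules are thus isomorphic. It follows that $\sH_{N,S}$ acts on $\sC_S(a,b)$ through $\mathcal E_S$, and that $\sC_S(a,b)$ corresponds to a form of $b$.

\begin{proposition}\label{prop:chainform}
This form is isomorphic to $\sX_{b,S}$.
\end{proposition}

\begin{proof}
We use two facts that hold over any field. By Frobenius reciprocity, every non-zero quotient of the chain has the weight obtained by concatenating the rows in the order $1,\dots,n$. The chain is also coinduced from the segments taken in the reverse order \cite{GV}. So every non-zero submodule has the weight obtained by concatenating the rows in the order $n,\dots,1$.

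Let $t$ be active for $b$, with hyperplane $x_i-x_j=c$, where $i<j$ and $c\in\ell\Z$. Modulo $\alpha_t$ we have $z_j=z_i\tilde p^{\,c}$, while $\tilde p$ is not a root of unity. The rows $i$ and $j$ then consist of the values $z_i\tilde p^{\,k}$ with $k$ in the intervals
\[
[\alpha_i,\beta_i)=[a_i,b_i)\quad\text{and}\quad[\alpha_j,\beta_j)=[a_j+c,b_j+c).
\]
No other row contains such a value. Passing from $b$ to $tb$ exchanges $\beta_i$ and $\beta_j$.

By lemma \ref{lem:test}(a), we have $tb\geq a$, and the reduction of $\sC_S(a,tb)$ is one of the two factors of the reduction of $\sC_S(a,b)$. These two modules cannot have the same dimension, so $\alpha_i\neq\alpha_j$. Since $b<tb$, the differences $\alpha_i-\alpha_j$ and $\beta_i-\beta_j$ have the same sign.

Suppose that $b\prec tb$. Then $\beta_j<\beta_i$, and so $\alpha_j<\alpha_i\leq\beta_j<\beta_i$. The exponents $\alpha_j$ and $\beta_i-1$ each occur exactly once in the two rows. For $tb$ both belong to the row $[\alpha_j,\beta_i)$, so $\alpha_j$ precedes $\beta_i-1$ in every weight of $\sC_S(a,tb)$. In the concatenation of the rows of $b$ in the order $1,\dots,n$, on the contrary, $\beta_i-1$ precedes $\alpha_j$. So the factor attached to $tb$ is not a quotient, and it must be a submodule.

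If $tb\prec b$, the roles of $i$ and $j$ are exchanged. The same comparison, made with the reverse concatenation, shows that this factor is not a submodule. Lemma \ref{lem:test}(c) ends the proof.
\end{proof}

\begin{proof}[Proof (theorem \ref{thm:chain})]
Specialize propositions \ref{prop:surj} and \ref{prop:chainform} at the closed point. The submodules of $\sC(a,b)$ correspond to those of
\[
M'=\bigoplus_{x\in\Lambda'}(\sX_b)_x
\]
over the subalgebra $\sE'\subset\sE$ attached to $\Lambda'$. This algebra is non-negatively graded and semisimple in degree $0$. So the filtration of $M'$ by degree has semisimple layers. By theorem \ref{thm:X}, the degrees lie between $-\nu$ and $\nu-\nu_\Lambda$. This proves (a).

Under the hypotheses of (b), $I_A$ is the stabilizer of $L_a$. The quotient $L_a/L$ of a graded lattice is a nilpotent representation of the cyclic quiver with $\ell$ vertices, and it has at most $n$ indecomposable summands. The description of $X$ in the proof of proposition \ref{prop:surj} gives a smooth map from $X^\sigma$ to the stack of these representations. The $I_A$-orbits are the preimages of the isomorphism classes, and $\mathcal L$ is the pullback of the sum of Lusztig's sheaves.

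By \cite{Lu92}, the intersection complex of an isomorphism class occurs in this sum if and only if the class is aperiodic. This is automatic for a representation with fewer than $\ell$ summands. Hence $\Lambda'=\{x\in\Lambda\mid x\geq a\}$. Let $\sL(a,x)$ be the simple module that corresponds to $\IC_x$. Part (b) now follows from theorem \ref{thm:X}.

For (c), multiplication by $\tau^c$ identifies $\Fl_\Lambda$ with $\Fl_{\Lambda+c\mathbf 1}$. So $\sC(a,b+c\mathbf 1)$ corresponds to the truncation $M'$ of the same module $\sX_b$ to the set $\Lambda'_c=\{x\mid x+c\mathbf 1\geq a\}$. These sets increase with $c$ and exhaust $\Lambda$.

Fix $x$. By theorem \ref{thm:X} and proposition \ref{prop:koszul}, the part of $(\sX_b)_x$ of degree $i-\nu$ is spanned by products of $i$ elements of $\sE$ of degree $1$, applied to vectors of degree $-\nu$. Finitely many such products suffice, and they involve finitely many points of $\Lambda$. Once $\Lambda'_c$ contains these points, the radical filtration of $M'$ agrees with the filtration by degree on the component at $x$. The same argument, applied to the dual module, deals with the socle filtration. Finally, we apply this to a point $x$ that occurs in degree $\nu-\nu_\Lambda$, and find that the Loewy length is $2\nu-\nu_\Lambda+1$ for large $c$.
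\end{proof}

\section{Concluding remarks}

The three theorems come from one object, the module $\sX_y$. Two features of this module account for them. Its graded character is read from the periodic module, and a bound on the number of folds of a gallery confines it to $2\nu+1$ degrees. It is generated in its lowest degree, as we proved by starting from the affine Grassmannian and crossing walls upwards. Dualizing gives the socle, and the Koszul property turns the grading into the Loewy series.

Lemma \ref{lem:test} also explains the observation of \cite{PSA} that about half of the arrows of a cellular module are reversed in the chain. Along each resonance hyperplane, a chain or a Wakimoto module looks like a standard module or like its dual. The choice is made by the sign of the finite part of the corresponding root, and these choices determine the module. The proofs identify the modules themselves, and not only their layers: the lattice of submodules of a Wakimoto module is that of $\sX_y$, and the lattice of submodules of a chain is that of a truncation of $\sX_y$.

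Some cases are left open. We have not treated negative or irrational shifted levels. For degenerate weights of W-algebras, the reduction functor kills some simple modules. Theorem \ref{thm:wak} and (R1) still give a filtration of the Fock module with at most $2\nu+1$ semisimple layers, but we have not determined its socle series. The same is true of the chains for which two of the $a_i$ are congruent modulo $\ell$, or for which $\ell\leq n$. Finally, our comparison between the lattice and the continuum is algebraic, and says nothing about the convergence of the Hamiltonians.

\appendix
\section{A bound on degrees in the periodic module}\label{app:fold}

The following bound is due to Lusztig \cite{Lu80}. We include its short proof.

\begin{lemma}\label{lem:fold}
For every alcove $A$ and every $w\in W$, the coefficients of $A\cdot b_w$ lie in $v^{-\nu}\Z[v]$.
\end{lemma}

\begin{proof}
Since $b_w\in\sum_z\Z[v]H_z$, it is enough to treat $A\cdot H_z$. As $b_s=H_s+v$, formula \eqref{eq:per} gives
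\[
C\cdot H_s=Cs\quad\text{if }C\prec Cs,\qquad C\cdot H_s=Cs+(v^{-1}-v)C\quad\text{if }Cs\prec C.
\]
Expand $A\cdot H_z$ along a reduced word of $z$. Each term is obtained from a minimal gallery from $A$ to $Az$ by folding it at some of the steps that would go downwards. Each fold contributes a factor $v^{-1}-v$.

Let $\xi$ be a regular vector joining a point of $A$ to a point of $Az$. The minimal gallery crosses each of its walls in the direction of $\xi$. At a fold along a wall with root $\alpha\in\Phi^+$, the current direction $\xi'$ satisfies $\langle\alpha,\xi'\rangle<0$. The rest of the gallery is then reflected, and its direction becomes $s_\alpha\xi'$. This strictly decreases the number of positive roots that are negative on the direction. There are therefore at most $\nu$ folds.
\end{proof}

\end{document}
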